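\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,times,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Iin}{I_{\mathrm{in}}}
\newcommand{\Iout}{I_{\mathrm{out}}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\TT}{\mathcal{T}}

\title{The general scheduling problem: a quasi-polynomial time\\ approximation scheme and hardness of approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the general scheduling problem (GSP), $n$ jobs with release times must be scheduled preemptively on one machine. Each job has its own non-decreasing cost function of its completion time, and the total cost is to be minimized. The best known approximation ratios are $O(\log\log P)$ in polynomial time, where $P$ is the ratio of the largest to the smallest processing time [Bansal and Pruhs, SICOMP 2014], and $2+\eps$ in quasi-polynomial time for quasi-polynomially bounded integer processing times [Armbruster, Rohwedder, Wiese, 2025]. It was open whether GSP has a PTAS.

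We improve the ratio $2+\eps$ to $1+\eps$, with a running time of $2^{O(\log^{13}(n+p_{\max})/\eps)}$, where $p_{\max}$ is the largest processing time. We also show that both limitations of this result are necessary. For unbounded processing times GSP is APX-hard, and under the Exponential Time Hypothesis it has no PTAS even if $p_{\max}\le n$. Finally, for arbitrary processing times we give a randomized polynomial time $O(\log\log n)$-approximation algorithm.
\end{abstract}

\section{Introduction}

An instance of the general scheduling problem (GSP) consists of a set $J$ of $n$ jobs. Job $j$ has a processing time $p_j\in\N$, a release time $r_j\in\N_0$, and a non-decreasing function $\cost_j$ with values in $\mathbb{Q}_{\ge0}\cup\{\infty\}$. A single machine must process each job $j$ for $p_j$ time units, not before $r_j$, and preemption is allowed. The goal is to minimize $\sum_j\cost_j(C_j)$, where $C_j$ is the completion time of $j$. This model contains weighted completion time, weighted flow time, weighted tardiness, and the weighted number of late jobs. It also allows each job to follow a different one of these objectives, or to have a hard deadline.

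Bansal and Pruhs~\cite{BP14} introduced GSP and gave a polynomial time $O(\log\log P)$-approximation algorithm, where $P=\max_jp_j/\min_jp_j$. Since then, much more has been learned about special cases. In particular, a line of work on weighted flow time~\cite{BGK18,FKL19} led to a PTAS~\cite{ARW23}. These algorithms rely on the specific shape of the cost functions.

For arbitrary cost functions, Armbruster, Rohwedder, and Wiese~\cite{ARW25} recently obtained a $(2+\eps)$-approximation in time $2^{\mathrm{poly}((1/\eps)^{1/\eps}\log(n+p_{\max}))}$, where $p_{\max}=\max_jp_j$. For weighted tardiness their ratio is $1+\eps$. They reduce GSP to a rectangle covering problem and halve the time axis recursively. The factor $2$ arises because some rectangles are paid for on both sides of a cut. They list as open whether GSP has a polynomial time constant factor approximation, and whether it even has a PTAS.

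\subsection{Our contribution}

Our main result removes the factor $2$ for all cost functions.

\begin{theorem}\label{thm:main}
For each $\eps\in(0,1]$ there is a deterministic $(1+\eps)$-approximation algorithm for GSP with running time $2^{O(\log^{13}(n+p_{\max})/\eps)}$.
\end{theorem}

The exponent is linear in $1/\eps$, which improves on~\cite{ARW25} also for weighted tardiness. One would like to drop the bound on the processing times, or to obtain polynomial running time. We show that neither is possible under standard assumptions. In particular, the question about a PTAS has a negative answer.

\begin{theorem}\label{thm:hard}
There is a constant $\eps_0>0$ such that the following holds.
\begin{enumerate}
\item[(a)] It is $\mathsf{NP}$-hard to approximate GSP within a factor of $1+\eps_0$.
\item[(b)] Under the Exponential Time Hypothesis (ETH), there is no polynomial time $(1+\eps_0)$-approximation algorithm for GSP, even for instances with $p_{\max}\le n$.
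\end{enumerate}
\end{theorem}

By (a), no approximation scheme for GSP runs in time quasi-polynomial in the input length, unless $\mathsf{NP}\subseteq\mathrm{DTIME}(2^{\mathrm{poly}(\log n)})$. For exponentially large processing times, the ratio $O(\log\log P)$ of~\cite{BP14} can be of order $\log n$. We improve it exponentially in this range.

\begin{theorem}\label{thm:poly}
There is a randomized polynomial time $O(\log\log n)$-approximation algorithm for GSP with arbitrary processing times.
\end{theorem}

We do not settle whether a constant ratio is possible in polynomial time.

Our algorithm for Theorem~\ref{thm:main} works with schedules directly. It cuts out a \emph{block}, which is an interval in which the machine runs only jobs released in that interval. This yields an inner and an outer subproblem, and both are again instances of GSP. The difficulty lies with the jobs that are released in the block but finish much later. Each of them must go to exactly one subproblem, and we can guess only polylogarithmically many numbers.

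We use an idea from~\cite{ARW25}: augment the optimal solution greedily, so that one part of it becomes easy to guess and the rest gains slack. We apply it to the deadlines of the jobs, and we do so for all possible blocks at once, before the block is chosen. Afterwards, some of the late jobs can be recognized from a few thresholds, and we hand them to the outer subproblem. For the other late jobs there is enough slack to round their deadlines down to few values. They stay in the inner subproblem, and the outer subproblem reserves time for them through placeholders of cost zero. Hence no job is paid for twice.

For Theorem~\ref{thm:hard} we show that release times can simulate a capacitated covering problem on a broom, that is, on several paths that merge into one. Chakrabarty, Grant, and K\"onemann~\cite{CGK10} used a broom with decreasing priorities to prove that priority tree cover is APX-hard, and our construction builds on this idea. To obtain part (b), we send values from a large alphabet through the broom. We encode them in the endpoints of the paths, which keeps the processing times small.

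For Theorem~\ref{thm:poly} we follow the LP rounding framework of~\cite{BP14}. The new ingredient is an uncrossing lemma for the residual demands. It allows us to describe the covering constraints by orthants in $\mathbb{R}^3$, with each job taking part in only $O(\log n)$ such systems.

\subsection{Other related work}

If all release times are equal, GSP has a polynomial time $(4+\eps)$-approximation~\cite{CMSV17}. For this case, a quasi-polynomial time $(e+\eps)$-approximation~\cite{HMW14} was later improved to a QPTAS~\cite{AHMVW17}. Weighted completion time with release times has a PTAS~\cite{Afrati99}. Our rounding of deadlines is a form of linear grouping~\cite{FL81}, and guessing coarse profiles in a recursion of logarithmic depth is familiar from the QPTAS for unsplittable flow on a path~\cite{BCES06}. The framework of~\cite{BP14} combines knapsack cover inequalities~\cite{CFLP00}, a partition of the constraints into heavy and light ones~\cite{CGK10}, and quasi-uniform sampling~\cite{Var10,CGKS12,BP12}.

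\section{Algorithmic framework}\label{sec:framework}

We assume that the cost functions can be evaluated at integer times in polynomial time. In Theorem~\ref{thm:main}, an evaluation or an arithmetic operation on costs counts as one step. We set $\cost_j(t)=0$ for $t\le r_j$ and write $p(J')=\sum_{j\in J'}p_j$. Logarithms have base $2$. \emph{Slot} $z\in\N$ is the time interval $[z-1,z)$. Job $j$ consists of $p_j$ \emph{units}, each of which needs one slot and inherits the release time and any deadline of $j$.

The following criterion is classical. We include the proof since we will use the greedy procedure.

\begin{lemma}\label{lem:edf}
Integer deadlines $d_j\ge r_j$ can all be met if and only if
\begin{equation}\label{eq:edf}
p(\{j: r_j\ge s,\ d_j\le t\})\le t-s\qquad\text{for all integers }0\le s\le t .
\end{equation}
In that case they are met by the \emph{greedy procedure}, which takes the units in order of non-decreasing deadline and puts each into the first free slot that starts at or after its release time.
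\end{lemma}
\begin{proof}
Necessity is clear. Suppose that the procedure puts a unit with deadline $t$ into a slot $z>t$. Let $[s,z)$ be the longest interval ending at $z$ that is fully occupied at this moment. All units in it have deadline at most $t$. They are released at or after $s$, since $s=0$ or slot $s$ is free. So \eqref{eq:edf} fails for $(s,t)$.
\end{proof}

Running earliest-deadline-first with the completion times of any schedule as deadlines delays no job. Hence some optimal schedule preempts only at integer times and never idles while a job is available. All schedules that never idle in this way have the same busy periods, and we can treat these separately.

It therefore suffices to consider \emph{compact instances}. In these, the jobs must be scheduled in the slots $1,\dots,T$, where $T=p(J)$ is the \emph{horizon}. We write $\OPT(I)$ for the optimal cost of a compact instance $I$, which is $\infty$ if there is no such schedule. A compact instance comes with a \emph{grid} $G\subseteq\{0,\dots,T\}$ such that
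\begin{itemize}
\item $G$ contains $0$, $T$, and all release times, and
\item for any two consecutive points $a<a'$ of $G$, each cost function is constant on the \emph{period} $\{a+1,\dots,a'\}$.
\end{itemize}
Initially $T\le np_{\max}$ and $G=\{0,\dots,T\}$. Our recursion shrinks the grid until the following lemma applies.

\begin{lemma}\label{lem:base}
A compact instance can be solved optimally in time $(T+1)^{O(|G|)}$.
\end{lemma}
\begin{proof}
It suffices to decide how many units of each job go into each period after its release time. The cost of a job depends only on the last period that it uses. A dynamic program goes through the jobs and stores the minimum cost for each vector of period loads.
\end{proof}

\begin{defn}
A \emph{split} $(s,e,J',\lambda)$ of a compact instance consists of integers $0\le s<e\le T$, a set $J'$ of jobs released in $[s,e)$ with $u:=p(J')-(e-s)\ge0$, and a non-decreasing function $\lambda:\{1,\dots,u\}\to\{e,\dots,T\}$.
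\end{defn}

Intuitively, the jobs in $J'$ receive the interval $[s,e)$ and $u$ further slots, the $i$-th of which ends by time $\lambda(i)$. Formally, a split defines two compact instances.

\paragraph{The inner instance $\Iin$.}
It has the jobs $J'$ and the slots $s+1,\dots,e+u$. Completing $j$ at a time $z\le e$ costs $\cost_j(z)$, and completing it at time $e+i$ costs $\cost_j(\lambda(i))$. The grid consists of $G\cap[s,e]$, the points $s$ and $e$, and the point $e+i$ for each $i$ that is the last index with its value of $\lambda$. Finally, we shift all times by $-s$.

\paragraph{The outer instance $\Iout$.}
It has the jobs $J\setminus J'$ and $u$ \emph{placeholders} of length $1$ that are released at time $e$. Placeholder $i$ has cost $0$ until time $\lambda(i)$ and cost $\infty$ afterwards. We delete the slots in $[s,e)$ and renumber the others. The cost of finishing a job in a given slot does not change. Thus a time $z$ is mapped to
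\[
\pi(z):=\min\{z,s\}+\max\{z-e,0\},
\]
and the release times are mapped accordingly. The grid is the image under $\pi$ of $G$, of $s$, and of the values of $\lambda$. The horizon is $T-(e-s)=p(J\setminus J')+u$.

\begin{lemma}\label{lem:combine}
Schedules for $\Iin$ and $\Iout$ of finite costs $c$ and $c'$ can be combined in polynomial time into a schedule for $I$ of cost at most $c+c'$.
\end{lemma}
\begin{proof}
Use the inner schedule in $[s,e)$ and the outer schedule elsewhere. Give the slot of placeholder $i$ to the job that uses slot $e+i$ in the inner schedule. This slot starts at or after $e$, so release times are respected. A job whose last inner slot is $e+i$ now finishes by time $\lambda(i)$, because $\lambda$ is non-decreasing.
\end{proof}

The core of our algorithm is the next lemma, which we prove in Section~\ref{sec:split}.

\begin{lemma}\label{lem:split}
Let $\delta\in(0,1]$, $L\in\N$, and $\kappa:=1+2L^4\lceil 4L^4/\delta\rceil$. Given a compact instance $I$ with $1\le T\le2^{L-1}$, we can compute a list of splits in time $2^{O(\kappa L)}$ such that, if $\OPT(I)<\infty$, one of them satisfies:
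\begin{enumerate}
\item[(i)] the grids of $\Iin$ and $\Iout$ have at most $\frac23|G|+\kappa+4$ points each, and
\item[(ii)] $\OPT(\Iin)+\OPT(\Iout)\le(1+3\delta L^2)\OPT(I)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $L:=\lceil\log(np_{\max})\rceil+1$ and $\delta:=\eps/(24L^3)$, so that $\kappa=O(L^{11}/\eps)$. Splitting never increases the horizon, so we can use these values throughout the recursion.

If $|G|\le6(\kappa+4)$, we apply Lemma~\ref{lem:base}. Otherwise, we try each split in the list of Lemma~\ref{lem:split} for which both grids have at most $\frac56|G|$ points. This includes every split satisfying (i). We solve both instances recursively, combine the schedules by Lemma~\ref{lem:combine}, and return the cheapest result. If no split gives finite cost, we report $\infty$.

The initial grid has at most $2^L$ points, so the recursion depth is at most $4L$. The approximation ratio is at most $(1+3\delta L^2)^{4L}\le\exp(\eps/2)\le1+\eps$. Each call takes time $2^{O(\kappa L)}$ and makes at most that many recursive calls. The total running time is $2^{O(\kappa L^2)}=2^{O(L^{13}/\eps)}$.
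\end{proof}

\section{Finding a good split}\label{sec:split}

We now prove Lemma~\ref{lem:split}. Assume that $\OPT:=\OPT(I)$ is finite, and let $d_j$ be the completion time of job $j$ in a fixed optimal schedule.

\subsection{A structured near-optimal solution}

Let $c_{\max}:=\max_j\cost_j(d_j)$. The \emph{budgets} are the values in $\C:=\{2^{-i}c_{\max}:0\le i<L\}$. Let $c_j$ be the smallest budget that is at least $\cost_j(d_j)$. Since there are at most $2^{L-1}$ jobs,
\begin{equation}\label{eq:budget}
\sum_jc_j\le2\,\OPT+c_{\max}\le3\,\OPT .
\end{equation}
The \emph{reach} of job $j$ with budget $c$ is $\rho_j(c):=\max\{z\in\{0,\dots,T\}:\cost_j(z)\le c\}$. Note that $d_j\le\rho_j(c_j)$.

\paragraph{Groups and bundles.}
A \emph{dyadic interval} has the form $[a2^h,(a+1)2^h)$ with integers $a\ge0$ and $0\le h<L$. Each dyadic interval and each $i\in\{0,\dots,L-1\}$ define a \emph{group}. It consists of the jobs $j$ that are released in this interval and have $2^i\le p_j<2^{i+1}$.

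For a group $H$ and a budget $c$, the \emph{list of $(H,c)$} contains the jobs $j\in H$ with $c_j=c$, sorted by $d_j$ and numbered from $0$. Each dyadic interval of positions in this list defines a \emph{bundle} of $(H,c)$. We regard groups and bundles with different defining data as different. Each job lies in $L$ groups and in at most $L^2$ bundles.

\paragraph{Reserves.}
Let $Q$ be a bundle of $(H,c)$ and let $\tau_Q:=\max_{j\in Q}d_j$. A \emph{candidate} for $Q$ is any job $j\in H$ with $\rho_j(c)\ge\tau_Q$, whatever its own budget $c_j$ is. The \emph{reserve} $R_Q$ consists of the $\lfloor\delta|Q|\rfloor$ candidates with the \emph{smallest} values $d_j$, or of all candidates if there are fewer. We allow the jobs in $R_Q$ to finish as late as $\tau_Q$, that is, we define
\[
d_j^+:=\max\bigl(\{d_j\}\cup\{\tau_Q:j\in R_Q\}\bigr).
\]

\begin{lemma}\label{lem:cost}
We have $\sum_j\cost_j(d_j^+)\le(1+3\delta L^2)\OPT$.
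\end{lemma}
\begin{proof}
Let $Q$ be a bundle of $(H,c)$. Each $j\in R_Q$ has $\cost_j(\tau_Q)\le c$, so $Q$ increases the cost by at most $\delta|Q|c=\delta\sum_{j\in Q}c_j$. We sum over all bundles and use \eqref{eq:budget}.
\end{proof}

\paragraph{The block.}
Let $S^+$ be the schedule that the greedy procedure computes for the deadlines $d^+$. Since $d_j\le d_j^+\le T$, it meets these deadlines and fills the slots $1,\dots,T$.

\begin{lemma}\label{lem:block}
There are integers $0\le s<e\le t\le T$ such that
\begin{enumerate}
\item[(a)] $\frac13|G|\le|G\cap[s,e]|\le\frac23|G|+2$,
\item[(b)] if $S^+$ runs a unit of $j$ in $[s,e)$, then $r_j\ge s$ and $d_j^+\le t$, and
\item[(c)] if $r_j\in[s,e)$ and $S^+$ runs a unit of $j$ outside $[s,e)$, then $d_j^+\ge t$.
\end{enumerate}
\end{lemma}
\begin{proof}
At any moment of the greedy procedure, call a maximal interval of occupied slots a \emph{run}. Consider the first moment at which some run $[s,e)$ satisfies $|G\cap[s,e]|\ge|G|/3$, and let $t$ be the deadline of the unit that has just been placed. The run consists of the new slot and at most two earlier runs, which gives (a).

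All units placed so far have deadline at most $t$, and hence $e\le t$. No unit in the run is released before $s$, since $s=0$ or slot $s$ is still free. This gives (b). Slot $e+1$ is free as well. So every unit that is released in $[s,e)$ and has already been placed lies in the run. The units not yet placed have deadline at least $t$, which gives (c).
\end{proof}

We fix such $s,e,t$ and call $[s,e)$ the \emph{block}. Let $J_B$ be the set of jobs released in it. We partition $[s,e)$ into its at most $2L$ maximal dyadic intervals. This partitions $J_B$ into a family $\HH$ of at most $2L^2$ groups.

\paragraph{The inner jobs.}
For $H\in\HH$ and $c\in\C$ we define the threshold
\[
\theta_{H,c}:=\max\{\rho_j(c):j\in H,\ d_j^+\le t\},
\]
with $\theta_{H,c}:=-1$ if there is no such job. We set
\begin{equation}\label{eq:inner}
J':=\bigcup_{H\in\HH}\{j\in H:\rho_j(c)\le\theta_{H,c}\text{ for all }c\in\C\}.
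\end{equation}
Then $J'$ contains every job $j\in J_B$ with $d_j^+\le t$, and thus every job that $S^+$ runs in the block. It may also contain many jobs that finish after $t$. The next lemma shows that these jobs have full reserves which the optimal schedule finishes by time $t$.

\begin{lemma}\label{lem:reserve}
There is a family $\Q$ of at most $2L^4$ bundles that covers $\{j\in J':d_j>t\}$ and such that each $Q\in\Q$ satisfies $\tau_Q>t$, $|R_Q|=\lfloor\delta|Q|\rfloor$, and $R_Q\subseteq\{j\in J_B:d_j\le t\}$.
\end{lemma}
\begin{proof}
Let $H\in\HH$ and $c\in\C$. The jobs with $d_j\le\theta_{H,c}$ form a prefix of the list of $(H,c)$. We partition this prefix into at most $L$ bundles and put those with $\tau_Q>t$ into $\Q$. Then $|\Q|\le2L^4$. A job $j\in J'\cap H$ satisfies $d_j\le\rho_j(c_j)\le\theta_{H,c_j}$, so it is covered if $d_j>t$.

Let $Q\in\Q$ be a bundle of $(H,c)$, and let $j^*$ attain the maximum in the definition of $\theta_{H,c}$. Then
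\[
d_{j^*}\le d_{j^*}^+\le t<\tau_Q\le\theta_{H,c}=\rho_{j^*}(c).
\]
So $j^*$ is a candidate for $Q$, and it is not in $R_Q$ because $d_{j^*}^+<\tau_Q$. Hence $R_Q$ has its full size, and each $j\in R_Q\subseteq H$ has $d_j\le d_{j^*}\le t$.
\end{proof}

\paragraph{Rounded deadlines.}
Let $\ell:=\lceil4L^4/\delta\rceil$. In each bundle $Q\in\Q$ we mark the last job and, counting backwards from it, every $\lceil|Q|/\ell\rceil$-th job. This marks at most $\ell$ jobs of $Q$, and at most $\lfloor|Q|/\ell\rfloor$ consecutive jobs of $Q$ are unmarked. Let $\Theta$ consist of $t$ and of all values $d_j>t$ of marked jobs. Then $|\Theta|\le\kappa$, and $\tau_Q\in\Theta$ for each $Q\in\Q$. We define
\[
\hat d_j:=\begin{cases}\max\{z\in\Theta:z\le d_j^+\}&\text{if }j\in J'\text{ and }d_j^+\ge t,\\ d_j^+&\text{otherwise.}\end{cases}
\]
The schedule $S^+$ runs exactly $u=p(J')-(e-s)$ units of $J'$ outside the block. By Lemma~\ref{lem:block}(c), their deadlines $\hat d_j$ lie in $\Theta$. We sort these units by $\hat d_j$ and let $\lambda(i)$ be the deadline of the $i$-th one. This defines our \emph{reference split} $(s,e,J',\lambda)$.

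\subsection{Algorithm}

We enumerate all possibilities for the following data.
\begin{itemize}
\item The values $s$, $e$, and $c_{\max}$. The latter equals $\cost_j(z)$ for some job $j$ and some $z\le T$, so there are $(T+1)^{O(1)}$ options.
\item The at most $2L^3$ thresholds $\theta_{H,c}\in\{-1,\dots,T\}$. They determine $J'$ through \eqref{eq:inner}.
\item A non-decreasing function $\lambda$ with at most $\kappa$ different values. There are $(T+1)^{O(\kappa)}$ options.
\end{itemize}
We output every combination that forms a split. This takes time $2^{O(\kappa L)}$, and the output contains the reference split.

\subsection{Analysis}

It remains to show that the reference split has properties (i) and (ii). A rounded deadline $\hat d_j$ can be smaller than $d_j$. We first prove that the reserves compensate for this. For $z\ge t$ let
\[
E_z:=\{j:\hat d_j\le z<d_j\}\qquad\text{and}\qquad F_z:=\{j\in J_B:d_j\le z<\hat d_j\}.
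\]

\begin{lemma}\label{lem:exchange}
For each $z\ge t$ we have $p(E_z)\le p(F_z)$.
\end{lemma}
\begin{proof}
Each job $j\in E_z$ lies in $J'$ and has $d_j>t$, so $\Q$ covers $E_z$. Consider a bundle $Q\in\Q$ that meets $E_z$. Then $z<\tau_Q$. By Lemma~\ref{lem:reserve} and since $\tau_Q\in\Theta$, each $j\in R_Q$ satisfies $d_j\le t\le z<\tau_Q\le\hat d_j$. Hence $R_Q\subseteq F_z$.

Each $j\in E_z\cap Q$ satisfies $d_j>z$ and $\Theta\cap(z,d_j]=\emptyset$. The jobs of $Q$ with these two properties are consecutive and unmarked, so $|E_z\cap Q|\le|Q|/\ell$. The integer $4L^4|E_z\cap Q|$ is therefore at most $\lfloor\delta|Q|\rfloor=|R_Q|$. Processing times within a group differ by a factor of less than $2$, and we obtain
\[
p(E_z\cap Q)\le\frac{p(R_Q)}{2L^4}\le\frac{p(F_z)}{2L^4}.
\]
Summing over the at most $2L^4$ bundles proves the claim.
\end{proof}

\begin{lemma}\label{lem:outer}
We have $\OPT(\Iout)\le\sum_{j\notin J'}\cost_j(d_j^+)$.
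\end{lemma}
\begin{proof}
The units of $\Iout$ correspond to the units that $S^+$ runs outside the block, where the placeholders correspond to those of $J'$. A unit of job $j$ has release time $\pi(r_j)$ in $\Iout$. This also holds for $j\in J'$, since then $\pi(r_j)=\pi(e)$. We give the unit the deadline $\pi(\hat d_j)$. A schedule that meets these deadlines has at most the claimed cost, so it suffices to verify \eqref{eq:edf}.

Let $0\le a'\le z'$. Let $a$ be the smallest preimage of $a'$ under $\pi$, and let $z$ be the largest preimage of $z'$. Then $a\le s$ or $a>e$, and $[a,z)\setminus[s,e)$ consists of $z'-a'$ slots. Let $\nu$ be the number of units outside the block with $r_j\ge a$ and $\hat d_j\le z$. We must show that $\nu\le z'-a'$.

If $a>e$ or $z<t$, then all these units have $\hat d_j=d_j^+$. So $S^+$ runs them in $[a,z)\setminus[s,e)$, and we are done.

Otherwise $a\le s$ and $z\ge t\ge e$. By Lemma~\ref{lem:block}(b), the $e-s$ units in the block also satisfy $r_j\ge a$ and $\hat d_j\le z$. All jobs in $F_z$ have $r_j\ge a$. Therefore
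\[
\nu+(e-s)=p(\{j:r_j\ge a,\ \hat d_j\le z\})\le p(\{j:r_j\ge a,\ d_j\le z\})+p(E_z)-p(F_z)\le z-a,
\]
where we used Lemma~\ref{lem:exchange} and \eqref{eq:edf} for the deadlines $d$. Thus $\nu\le z-a-(e-s)=z'-a'$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
For the reference split, the grid of $\Iin$ has at most $|G\cap[s,e]|+2+\kappa$ points, and the grid of $\Iout$ has at most $|G\setminus[s,e]|+1+\kappa$ points. So (i) follows from Lemma~\ref{lem:block}(a).

To schedule $\Iin$, we copy $S^+$ in the block and append the other $u$ units of $J'$ in the order that defines $\lambda$. Each job $j\in J'$ then pays at most $\cost_j(d_j^+)$. Together with Lemmas~\ref{lem:outer} and~\ref{lem:cost}, this gives (ii).
\end{proof}

\section{Hardness of approximation}\label{sec:hard}

We prove Theorem~\ref{thm:hard} through the following \emph{broom covering problem} (BCP). We are given disjoint non-empty sequences of points. One of them is the \emph{handle} and the others are \emph{bristles}. Each point $z$ has a demand $D(z)\in\N_0$. We are also given \emph{items}, each with a size and a cost in $\N$. An item covers either a non-empty interval of one sequence, or a suffix of one bristle together with a non-empty prefix of the handle. A \emph{cover} is a set of items such that for each point $z$, those that cover $z$ have total size at least $D(z)$. We seek a cover of minimum cost.

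\begin{lemma}\label{lem:embed}
Consider an instance of BCP with $m$ points and $m'$ items, and let $\Lambda$ be one plus the largest demand plus the total size of all items. In polynomial time we can construct an instance of GSP with the same optimal cost, with $m+m'$ jobs, and with $p_{\max}=O(m\Lambda)$.
\end{lemma}

We reduce to BCP from constraint satisfaction. A \emph{2-CSP} has variables over an alphabet of size $\sigma$ and $k_0$ constraints, each of which lists the allowed pairs of values for two variables. In the \emph{$(\gamma,\Delta)$-gap problem}, each variable occurs at most $\Delta$ times. We must distinguish satisfiable instances from those in which every assignment violates at least $\gamma k_0$ constraints.

\begin{theorem}[\cite{ALMSS98,Din07,GLRSW24}]\label{thm:pcp}
There are constants $\gamma\in(0,1)$ and $\Delta\in\N$ such that the $(\gamma,\Delta)$-gap problem is $\mathsf{NP}$-hard and, under ETH, cannot be solved in time $f(k_0)\sigma^{O(1)}$ for any computable function $f$.
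\end{theorem}

The first statement is the PCP theorem. The second is the parameterized inapproximability hypothesis, which Guruswami, Lin, Ren, Sun, and Wu~\cite{GLRSW24} derived from ETH. Their parameter is the number of variables. This makes no difference, since replacing parallel constraints by proportionally many copies of their conjunction makes $k_0$ at most quadratic in that number and loses a constant factor in $\gamma$. The bound $\Delta$ comes from the standard degree reduction with expanders~\cite{Din07}, which keeps the alphabet and whose loss does not depend on it.

\begin{lemma}\label{lem:gadgets}
Let $\eps_0:=\gamma/(1000\Delta)$. From an instance of the $(\gamma,\Delta)$-gap problem we can compute in polynomial time a number $C^*$ and an instance of BCP with $O(k_0\sigma^2)$ points and items, whose sizes and demands are at most $(2k_0)^{O(k_0)}\sigma^{O(1)}$, such that the following holds. If the 2-CSP is satisfiable, there is a cover of cost $C^*$. If there is a cover of cost at most $(1+\eps_0)C^*$, some assignment violates fewer than $\gamma k_0$ constraints.
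\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
By Lemmas~\ref{lem:embed} and~\ref{lem:gadgets}, a $(1+\eps_0)$-approximation algorithm for GSP decides the gap problem. All numbers have polynomially many bits, which proves (a). For (b), we add $p_{\max}$ jobs of length $1$ whose cost is always zero. This does not change the optimum and ensures $p_{\max}\le n\le(2k_0)^{O(k_0)}\sigma^{O(1)}$. A polynomial time algorithm for these instances would solve the gap problem in time $(2k_0)^{O(k_0)}\sigma^{O(1)}$.
\end{proof}

\subsection{Reduction from BCP to GSP}

\begin{proof}[Proof of Lemma~\ref{lem:embed}]
We append a \emph{dummy point} to each sequence. Then we concatenate all sequences, with the handle last, and number the points $1,2,\dots$. A bristle with first point $a$ gets the release time $(a-1)\Lambda$, and the handle gets the release time $0$. Let $s(z)$ be the release time of the sequence containing $z$.

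An item whose first and last covered points are $a$ and $a'$ becomes a job that is released at $s(a)$ and whose length is the size of the item. The job costs $0$ until its \emph{early deadline} $a\Lambda$. It then costs as much as the item until its \emph{late deadline} $(a'+1)\Lambda$, and $\infty$ afterwards.

For each non-dummy point $z$ we add a \emph{filler} job with release time $s(z)$. It costs $0$ until its early deadline $z\Lambda$ and $\infty$ afterwards. We choose the lengths of the fillers in increasing order of $z$ such that
\begin{equation}\label{eq:filler}
p(\{j:r_j\ge s(z),\ j\text{ has early deadline at most }z\Lambda\})=z\Lambda-s(z)+D(z).
\end{equation}
Applying \eqref{eq:filler} to the last non-dummy point of a bristle shows:
\begin{itemize}
\item[$(*)$] the jobs that originate in a bristle with dummy point $z$ have total length at most $z\Lambda-s(z)$.
\end{itemize}
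From one point of a sequence to the next, $z\Lambda-s(z)$ grows by $\Lambda$, and at the first point of a bristle it equals $\Lambda$. So each filler has length at least $\Lambda$ minus the largest demand minus the total size of the items, which is $1$. For the first point of the handle the same bound follows from $(*)$. All lengths are $O(m\Lambda)$.

For a set $S$ of items, give the jobs of $S$ their late deadlines and all other jobs their early deadlines. It suffices to show that these deadlines satisfy \eqref{eq:edf} if and only if $S$ is a cover. Among the jobs counted in \eqref{eq:filler}, those with a deadline after $z\Lambda$ are exactly the items of $S$ that cover $z$. So for a non-dummy point $z$, condition \eqref{eq:edf} for $(s(z),z\Lambda)$ says exactly that the demand of $z$ is met.

We show that the other conditions then hold too. We need to check only pairs $(s,z\Lambda)$ in which $s<z\Lambda$ is a release time. If $z$ is a dummy point and $s=s(z)$, the load is at most $(z-1)\Lambda-s+D(z-1)\le z\Lambda-s$. If $s\ne s(z)$, then $s$ is the release time of a bristle that precedes the sequence of $z$. If $z$ lies in a bristle, we add the bounds $(*)$ for the preceding bristles released at or after $s$ to the condition for $(s(z),z\Lambda)$. If $z$ lies in the handle, then $s>0$, so only jobs from bristles count and $(*)$ suffices.
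\end{proof}

\subsection{Construction of the BCP instance}

We now turn to Lemma~\ref{lem:gadgets}. Let the alphabet be $\{0,\dots,\sigma-1\}$ and let $N:=\sigma^2$. We may assume that each constraint allows some pair and that each variable occurs somewhere. For each constraint on variables $x,x'$ we introduce a variable $x''$ whose domain consists of the numbers $\sigma a+a'$ for the allowed pairs $(a,a')$. We express $x''=\sigma x+x'$ by
\[
x''+\sigma(N-x)+(N-x')\ge(\sigma+1)N\qquad\text{and}\qquad(N-x'')+\sigma x+x'\ge N .
\]
We obtain $k:=2k_0$ inequalities of the form $\alpha_1\ell_1+\alpha_2\ell_2+\alpha_3\ell_3\ge\beta$. Here $1\le\alpha_h\le N$, and each $\ell_h$ is a \emph{literal}, that is, $x$ or $N-x$ for a variable $x$. Each variable $x$ has a domain $\Omega_x\subseteq\{0,\dots,N\}$ and occurs at most $2\Delta$ times. If a constraint is violated, then so is one of its two inequalities.

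A \emph{junction} is a sequence of $N$ consecutive points. Each item will have an \emph{index} $a\in\{0,\dots,N\}$. If the item \emph{ends in} a junction, it covers the first $a$ points of it. If it \emph{starts in} a junction, it covers all but the first $a$ points. Thus an item of index $a$ that ends in a junction and an item of index $a'$ that starts in it together cover the junction if and only if $a'\le a$. We set
\[
K:=121k,\qquad M:=2N^2+K,\qquad w_i:=(N+1)K^{k-i}\quad(i=1,\dots,k).
\]

\paragraph{Inequality gadgets.}
The handle consists of one gadget for each inequality $i=1,\dots,k$, in this order. Gadget $i$ is a sequence $z_0,Z_1,z_1,\dots,Z_6,z_6$, where each $z_h$ is a point and each $Z_h$ is a junction. For each $h\in\{1,2,3\}$ it has the following three \emph{families}, each with one item for every index $a\in\{0,\dots,N\}$. All sizes and demands of the gadget are given in multiples of $w_i$.
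\begin{center}
\begin{tabular}{l|l|l|l|l}
item & starts & ends & size & cost\\ \hline
$W_h[a]$ & in the bristle of the variable of $\ell_h$ & in $Z_h$ & $1$ & $h$\\
$Y_h[a]$ & in $Z_h$ & in $Z_{h+3}$ & $M$ & $9$\\
$X_h[a]$ & in $Z_{h+3}$ & at $z_6$ & $M+\alpha_ha$ & $3(4-h)$
\end{tabular}
\end{center}
We call the items $W_h[a]$ \emph{wires}. For $h=0,1,2$, the point $z_h$ and the points of $Z_{h+1}$ have demand $hM+3-h$. The point $z_6$ has demand $3M+\beta$, and all other points of the gadget have demand $3M$.

\paragraph{Variable gadgets.}
Let $U$ be $N+1$ plus the total size of all wires. Each variable $x$ has a bristle $z^+,Z^+,z^-,Z^-$, where $z^\pm$ are points and $Z^\pm$ are junctions. The wires for occurrences of the literal $x$ start in $Z^+$, and those for $N-x$ start in $Z^-$. Let $\omega^+$ and $\omega^-$ be the sums of $w_i$ over the occurrences of $x$ and of $N-x$, respectively, where $i$ is the inequality of the occurrence. The gadget has two families of items, all of which start at $z^+$:
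\begin{itemize}
\item for each index $a\in\Omega_x$, an item $V^+[a]$ of size $U-a$ and cost $1$ that ends in $Z^+$,
\item for each index $a\in\{0,\dots,N\}$, an item $V^-[a]$ of size $U-a$ and cost $2$ that ends in $Z^-$.
\end{itemize}
The demand is $2U-N$ at $z^+$, $U-N+\omega^+$ in $Z^+$, $U-N$ at $z^-$, and $\omega^++\omega^-$ in $Z^-$.

Let $C^*$ be the cost of taking one item from every family. This costs $51$ per inequality and $3$ per variable. There are at most $3k$ variables, so $C^*\le60k$. The bounds on the instance size claimed in Lemma~\ref{lem:gadgets} follow directly from the construction.

\subsection{Analysis}

Suppose first that an assignment satisfies all inequalities. For a variable with value $a$ we select $V^+[a]$ and $V^-[N-a]$. For each literal $\ell_h$ of an inequality we select the items of $W_h$, $Y_h$, and $X_h$ whose index is the value of $\ell_h$. The cost is $C^*$.

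In an inequality gadget, each point is covered by one of these three items for each $h$. This meets all demands before $z_6$, and the demand of $z_6$ is met because the inequality holds. In a bristle, both selected items have size at least $U-N\ge\omega^++\omega^-$, and their total size is $2U-N$. Each point of $Z^+$ is covered by $V^-[N-a]$, and in addition by $V^+[a]$ or by all selected wires of $x$. Each point of $Z^-$ is covered by $V^-[N-a]$ or by all selected wires of $x$ and $N-x$. Hence we have a cover.

Now let $S$ be a cover of cost at most $(1+\eps_0)C^*$. It has fewer than $K$ items. We call a gadget \emph{regular} if $S$ contains exactly one item from each of its families. Wires belong to their inequality gadget.

\begin{lemma}\label{lem:regular}
The cover $S$ pays at least $3$ for each variable gadget and at least $51$ for each inequality gadget. Equality holds only for regular gadgets. Moreover, the demands of each inequality gadget are met by its own items in $S$.
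\end{lemma}
\begin{proof}
In a variable gadget, $z^+$ needs at least two items. The point $z^-$ needs an item of $V^-$, since $U-N$ exceeds the total size of all wires. This proves the claim for variable gadgets.

Consider inequality gadget $i$. The only other items that cover its points are wires of later gadgets. Those in $S$ have total size less than $w_i$, because there are fewer than $K$ of them and each has size at most $w_i/K$. All sizes and demands of the gadget are multiples of $w_i$, so its own items meet its demands.

Among the items of the gadget in $S$ that cover $z_h$, let $g_h$ be the number of wires and $f_h$ the number of other items. The costs are chosen such that $S$ pays exactly $\sum_{h=0}^6(3f_h+g_h)$ for the gadget.

For $h\le2$ we have $f_hM+g_h\ge hM+3-h$ and $g_h<M$. So either $f_h=h$ and $g_h\ge3-h$, or $f_h\ge h+1$. The latter is impossible for $h=0$. Hence $3f_h+g_h\ge2h+3$, with equality only if $(f_h,g_h)=(h,3-h)$. For $h\ge3$ we have $g_h=0$ and $f_h\ge3$, since two items have total size at most $2M+2N^2<3M$. The total is at least $3+5+7+4\cdot9=51$.

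If equality holds, then $S$ contains $g_{h-1}-g_h=1$ item of $W_h$ and $f_h-f_{h-1}=1$ item of $Y_h$. Since $f_{h+3}=f_{h+2}$, it contains equally many items of $X_h$ and $Y_h$.
\end{proof}

We call a variable \emph{good} if its own gadget and the gadgets of all inequalities containing it are regular. We assign to a good variable the index of its selected item from $V^+$. The other variables get arbitrary values from their domains.

\begin{lemma}\label{lem:decode}
This assignment satisfies every inequality whose variables are all good.
\end{lemma}
\begin{proof}
Let $x$ be good, with selected items $V^+[a]$ and $V^-[a']$. The demand of $z^+$ gives $a'\le N-a$. Suppose that a selected wire of the literal $x$ has an index $a''>a$. Then point $a''$ of $Z^+$ is covered neither by this wire nor by $V^+[a]$. It receives at most $U+\omega^+-(N+1)$, which is less than its demand. Similarly, if a selected wire of $N-x$ has an index $a''>a'$, then point $a''$ of $Z^-$ receives less than $\omega^++\omega^-$. So the index of each selected wire of a good variable is at most the value of its literal.

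Now consider an inequality whose variables are good. Its gadget is regular. Fix $h\in\{1,2,3\}$. The selected items for the other two literals contribute $(h-1)M+3-h$ to each point of $Z_h$, and less than $3M$ to each point of $Z_{h+3}$. Both amounts are below the demand. So the selected items of $W_h$ and $Y_h$ together cover $Z_h$, and those of $Y_h$ and $X_h$ together cover $Z_{h+3}$. It follows that the index $a_h$ of the selected item of $X_h$ is at most the value of $\ell_h$. The demand of $z_6$ gives $\sum_h\alpha_ha_h\ge\beta$, so the inequality holds.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gadgets}]
We have already treated the satisfiable case. Costs are integers, so by Lemma~\ref{lem:regular} at most $\eps_0C^*\le60\eps_0k$ gadgets are not regular. Each of them prevents at most three variables from being good, and each variable occurs in at most $2\Delta$ inequalities. By Lemma~\ref{lem:decode}, at most $360\Delta\eps_0k=0.72\,\gamma k_0$ inequalities are violated. Hence fewer than $\gamma k_0$ constraints are violated.
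\end{proof}

\section{Arbitrary processing times}\label{sec:poly}

We now prove Theorem~\ref{thm:poly}. We call a $0/1$-matrix \emph{$\phi$-sparse} if for all $N,k\in\N$, every submatrix formed by $N$ columns has at most $\phi Nk^2$ distinct nonzero rows with at most $k$ ones. We use quasi-uniform sampling in the following form, which is also the form behind the ratio of~\cite{BP14}, where $\phi=O(\log P)$.

\begin{theorem}[\cite{Var10,CGKS12,BP12}]\label{thm:qus}
Let $B$ be a $\phi$-sparse matrix with $\phi\ge2$, let $w\ge0$ be a vector of column weights, and let $g$ be a vector of integer demands. Given $\xi$ with entries in $[0,1]$ and $B\xi\ge g$, we can compute in randomized polynomial time a $0/1$-vector $\xi'$ with $B\xi'\ge g$ and expected weight $O(\log\phi)\cdot w^\top\xi$.
\end{theorem}

The incidence matrix of points in $\mathbb{R}^3$ (rows) and translates of the negative orthant (columns) is $O(1)$-sparse. This is the bound of Clarkson and Shor~\cite{CS89} for objects of linear union complexity, which such orthants have~\cite{BSTY98}.

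\subsection{Relaxation}

We round each positive finite cost up to a power of $2$, which loses a factor of $2$. Let $\OPT<\infty$ be the resulting optimum, and let $T:=\max_jr_j+p(J)$. For each finite value that $\cost_j$ takes on $\{r_j,\dots,T\}$, let $\D_j$ contain the last time with this value. These sets have polynomial size and can be found by binary search. Let $\TT$ consist of all release times and all elements of the sets $\D_j$. Our task is to choose deadlines $d_j\in\D_j$ that satisfy \eqref{eq:edf} for all \emph{pairs} $s\le t$ in $\TT$.

For a vector $b$ with $b_j\in\D_j$ and a pair $(s,t)$, let
\[
A(s,t):=\{j:r_j\ge s,\ b_j\le t\}\qquad\text{and}\qquad D(s,t):=p(A(s,t))-(t-s).
\]
All feasible deadlines satisfy
\begin{equation}\label{eq:residual}
p(\{j\in A(s,t):d_j>t\})\ge D(s,t)
\end{equation}
for all pairs, and for $d\ge b$ these conditions are also sufficient.

Our linear program has variables $y_{j,d}\ge0$ for $d\in\D_j$ with $\sum_dy_{j,d}=1$, and it minimizes $\sum_{j,d}\cost_j(d)y_{j,d}$. We write
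\[
x_{j,t}:=\sum_{d>t}y_{j,d}\qquad\text{and}\qquad\mu(s,t,h):=\sum_{j\in A(s,t)}\min\{p_j/h,1\}\,x_{j,t}.
\]
By \eqref{eq:residual}, for every $b$ the knapsack cover inequalities
\begin{equation}\label{eq:kc}
\mu(s,t,D(s,t))\ge1\qquad\text{for all pairs with }D(s,t)>0
\end{equation}
hold for all integral solutions. For a given $y$ we check them only for the vector $b$ with $b_j:=\min\{d\in\D_j:x_{j,d}\le1/48\}$. As in~\cite{CFLP00,CGK10}, the ellipsoid method finds in polynomial time a point $y$ of cost at most $\OPT$ that passes this check. We fix this $y$ and its vector $b$. Since $\sum_{d\ge b_j}y_{j,d}>1/48$, we have $\sum_j\cost_j(b_j)\le48\,\OPT$.

We call a pair $(s,t)$ \emph{critical} if $D(s,t)>0$ and $D(s,t)\ge D(s',t)$ for all $s'\in\TT\cap[s,t]$. It suffices to satisfy \eqref{eq:residual} for the critical pairs, because $A(s',t)\subseteq A(s,t)$ for $s'\ge s$. The function $\mu(s,t,h)$ is continuous and non-increasing in $h$, and it tends to $0$. For a critical pair we let $q(s,t)$ be the largest $h$ with $\mu(s,t,h)\ge1/4$. By \eqref{eq:kc}, $q(s,t)\ge D(s,t)$. The following uncrossing lemma is the reason for working with $q$.

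\begin{lemma}\label{lem:uncross}
Let $(s,t)$ and $(s',t')$ be critical pairs and let $j$ be a job with $s\le r_j<s'\le t<b_j\le t'$. Then $p_j\le\max\{q(s,t),q(s',t')\}$.
\end{lemma}
\begin{proof}
Let $Y:=\{i:s\le r_i<s',\ t<b_i\le t'\}$, so $j\in Y$. Since both pairs are critical,
\[
h:=D(s,t')=\bigl(D(s,t)-D(s',t)\bigr)+D(s',t')+p(Y)\ge p(Y)\ge p_j .
\]
We have $A(s,t')\subseteq A(s,t)\cup A(s',t')\cup Y$, and $x_{i,t'}\le x_{i,t}$ for all jobs $i$. The jobs $i\in Y$ have $x_{i,t'}\le1/48$ and total length at most $h$. So \eqref{eq:kc} gives
\[
1\le\mu(s,t',h)\le\mu(s,t,h)+\mu(s',t',h)+1/48 .
\]
One of the two values of $\mu$ on the right is at least $1/4$, and the corresponding pair has $q\ge h\ge p_j$.
\end{proof}

\subsection{Rounding}

An \emph{extension} is a tuple $(j,d)$ with $d\in\D_j$ and $d>b_j$. Its weight is $\cost_j(d)$. We will select a set of extensions. The deadline of job $j$ is then the largest $d$ for which $(j,d)$ is selected, or $b_j$ if there is none.

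A critical pair $(s,t)$ is \emph{heavy} if the jobs $j\in A(s,t)$ with $p_j>q(s,t)$ satisfy $\sum_jx_{j,t}\ge1/8$, and \emph{light} otherwise. We treat the light pairs as in~\cite{CGK10,BP14}.

\begin{lemma}\label{lem:light}
We can select extensions of expected weight $O(\OPT)$ that ensure \eqref{eq:residual} for all light pairs.
\end{lemma}
\begin{proof}
For each $i\ge0$ we set up one covering problem for the jobs with $2^i\le p_j<2^{i+1}$. Its rows are the light pairs and its columns are the extensions of these jobs. Let $d^-$ denote the predecessor of $d$ in $\D_j$. Column $(j,d)$ has a one in row $(s,t)$ if $s\le r_j$ and $d^-\le t<d$. This is an orthant in the coordinates $(s,-t,t)$, so the matrix is $O(1)$-sparse.

We give column $(j,d)$ the value $48x_{j,d^-}\le1$. Row $(s,t)$ gets the demand $\lfloor48X_i\rfloor$, where $X_i$ is the sum of $x_{j,t}$ over the jobs $j\in A(s,t)$ of this problem. The fractional solution meets these demands. The positive weights of the extensions of one job are distinct powers of $2$. Hence the fractional weight, summed over all $i$, is at most
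\[
48\sum_j\sum_{d'\in\D_j}y_{j,d'}\sum_{d\in\D_j:\,d\le d'}\cost_j(d)\le96\,\OPT .
\]
We round each problem with Theorem~\ref{thm:qus}.

Let $(s,t)$ be light and let $q:=q(s,t)$. The jobs $j\in A(s,t)$ with $p_j\le q$ satisfy $\sum_jp_jx_{j,t}\ge q/8$, so $\sum_{i:2^i\le q}2^iX_i\ge q/16$. Each job has at most one column with a one in row $(s,t)$. The left side of \eqref{eq:residual} is therefore at least
\[
\sum_{i:2^i\le q}2^i(48X_i-1)\ge3q-2q\ge D(s,t).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:heavy}
We can select extensions of expected weight $O(\log\log n)\cdot\OPT$ that ensure \eqref{eq:residual} for all heavy pairs.
\end{lemma}
\begin{proof}
We say that an extension $(j,d)$ \emph{serves} a heavy pair $(s,t)$ if
\begin{equation}\label{eq:serve}
s\le r_j,\qquad b_j\le t,\qquad t<d,\qquad q(s,t)<p_j .
\end{equation}
One such extension suffices for \eqref{eq:residual}. The extensions that serve a heavy pair have total $y$-value at least $1/8$.

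We build a balanced binary search tree whose keys are the distinct release times. We assign each heavy pair $(s,t)$ to the highest node $v$ whose key lies in $[s,t]$. If $(j,d)$ serves the pair, then $r_j\in[s,t]$. So $v$ exists, and $r_j$ lies in the subtree of $v$. Any two pairs $(s,t)$ and $(s',t')$ at $v$ satisfy $s'\le t$, since both intervals contain the key of $v$.

Consider a node $v$ and a job $j$ whose release time lies in its subtree. We show that for the pairs at $v$, one of the four conditions in \eqref{eq:serve} is redundant.
\begin{itemize}
\item Job $j$ has \emph{type 1} at $v$ if no pair $(s,t)$ at $v$ satisfies $s\le r_j$, $t<b_j$, and $q(s,t)<p_j$. Then the second condition follows from the others. So each extension of $j$ acts as an orthant in the coordinates $(s,t,q(s,t))$.
\item Otherwise $j$ has \emph{type 2} at $v$. By Lemma~\ref{lem:uncross}, no pair $(s',t')$ at $v$ then satisfies $s'>r_j$, $b_j\le t'$, and $q(s',t')<p_j$. Hence the first condition follows from the others. So each extension of $j$ acts as an orthant in the coordinates $(-t,t,q(s,t))$.
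\end{itemize}
For each pair at $v$ we choose a type such that the serving extensions of jobs of this type have total $y$-value at least $1/16$. We form a matrix whose row for this pair has ones exactly at these extensions. The values $16y_{j,d}\le1/3$ cover each row at least once.

Fix $N$ columns, and let $N_v$ be the number of them whose job has its release time in the subtree of $v$. Then $\sum_vN_v=O(N\log n)$. The rows for one node $v$ and one type come from points and $N_v$ orthants. So among them there are $O(N_vk^2)$ distinct nonzero rows with at most $k$ ones. Summing over all nodes and both types shows that the matrix is $O(\log n)$-sparse, and Theorem~\ref{thm:qus} gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
We select the extensions from Lemmas~\ref{lem:light} and~\ref{lem:heavy}. The resulting deadlines $d\ge b$ satisfy \eqref{eq:residual} for all critical pairs, so earliest-deadline-first meets them. Their cost is at most $\sum_j\cost_j(b_j)$ plus the weight of the selected extensions. In expectation this is $O(\log\log n)\cdot\OPT$.
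\end{proof}

\end{document}
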